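\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title[Shrinking solitons with a fixed affine cone]{Uncountably many shrinking gradient K\"ahler-Ricci solitons with the same affine cone}
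\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq5$, the affine variety $\C^n$ underlies the tangent cone of uncountably many pairwise non-biholomorphic complete shrinking gradient K\"ahler-Ricci solitons with quadratic curvature decay. This disproves the finiteness expected by Conlon-Deruelle-Sun.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A \emph{shrinking gradient K\"ahler-Ricci soliton}, or \emph{shrinker}, is a complete K\"ahler manifold $(M,\,g,\,\omega)$ together with a smooth function $f$ such that $X=\nabla^g f$ is real holomorphic and
\begin{equation}\label{soliton}
\rho_\omega+\ddb f=\omega,
\end{equation}
where $\rho_\omega$ is the Ricci form. Shrinkers arise as blow-up limits at finite-time singularities of the K\"ahler-Ricci flow. Those with \emph{quadratic curvature decay} model singularities at which a compact analytic set is contracted to a point. Indeed, by \cite[Theorem A]{CDS}, such a shrinker has a K\"ahler cone $C_0$ as its tangent cone, and $M$ is a resolution of the normal affine variety $C_0$.

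Much is now known about the relation between a shrinker and its underlying complex manifold. The manifold is quasi-projective \cite{SZ}, and it determines the soliton vector field \cite{CDb} and the metric \cite{Esp,EZ} up to biholomorphism. Moreover, a shrinker on a resolution of a K\"ahler cone automatically has quadratic curvature decay \cite{CDa,LZ}. As for existence, the first non-flat examples with quadratic curvature decay are due to Feldman-Ilmanen-Knopf \cite{FIK}. The toric case is treated in \cite{Tor,WZ}, and existence on a resolution of a cone is reduced to the properness of the Ding functional in \cite{Ding}.

These results concern one resolution at a time. In \cite[Section 7.2]{CDS}, Conlon-Deruelle-Sun asked how many shrinkers with quadratic curvature decay can have a given affine cone as the complex space underlying their tangent cone. They showed that the answer for $\C^2$ is two, and they expected it to be finite for every affine cone. In this article, we show that finiteness already fails for $\C^n$.

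\subsection{Main results}
Our main result is the following.

\begin{mtheorem}[Failure of finiteness]\label{thmA}
For every $n\geq5$, there are uncountably many complete shrinking gradient K\"ahler-Ricci solitons with quadratic curvature decay, no two of them biholomorphic, whose tangent cones all have $\C^n$ as their underlying affine variety. For $n=5$, there is one for each smooth cubic threefold, taken up to projective equivalence.
\end{mtheorem}

The manifolds are explicit. Let $Z=\{P=0\}\subset\PP^{n-1}$ be a smooth hypersurface of degree $d$, where $3\leq d\leq n-2$. Blow up the origin of $\C^n$, and then blow up the copy of $Z$ inside the exceptional divisor. Call the result $\pi:M_Z\to\C^n$. Let
\[
W_Z:=\{[z:z_0]\in\PP^n\,|\,z_0^d=P(z)\}
\]
be the cyclic cover of $\PP^{n-1}$ branched along $Z$. This is a smooth Fano hypersurface.

\begin{mtheorem}[Existence]\label{thmB}
If $W_Z$ admits a K\"ahler-Einstein metric, then $M_Z$ admits a complete shrinking gradient K\"ahler-Ricci soliton with quadratic curvature decay. Its soliton vector field is the lift of $c\,r\partial_r$, where $r=|z|$ and $c>0$ depends only on $n$ and $d$. The affine variety underlying its tangent cone is $\C^n$.
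\end{mtheorem}

The hypothesis holds on a non-empty open set of hypersurfaces, so we obtain families with $\binom{n+d-1}{d}-n^2$ complex moduli. Finiteness does hold in dimension two by \cite[Theorem E]{CDS}. We do not decide dimensions three and four, and our examples do not contradict finiteness up to deformation.

We obtain the shrinker as a limit of compact solitons whose dimensions tend to infinity, and we do not use \cite{Ding}. The proof has three parts.
\begin{itemize}[leftmargin=*]
\item Proposition \ref{coercive} shows that the Ding functionals of the compact approximations are coercive, uniformly in their dimension. A partial Legendre transform \cite{Kis,BWN} reduces this to a Moser-Trudinger inequality for a pair $(\PP^{n-1},\,aZ)$. Algebraic reductions of this kind for blow-ups of $\PP^1$-bundles appear in \cite{CDFKM,Mal}.
\item Coercivity bounds the potentials from above only near $\pi^{-1}(0)$. To go further, we use the idea behind the weighted $L^2$-estimate of Conlon-Deruelle \cite[Proposition 2.4]{CDb}: the soliton potential grows at most exponentially along the flow of $X$, and integrating it along the flow controls the K\"ahler potential with no curvature bound. They apply this to a given soliton. In Proposition \ref{flow}, we turn it into an a priori estimate.
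\item Proposition \ref{lower} makes the soliton potential of the limit proper, and completeness then follows from a gradient bound. The closest precedent is the work of Wang-Zhu \cite{WZ}, who obtain complete toric shrinkers as limits of singular compact solitons in the same way.
\end{itemize}

\subsection{Notation}
The following notation is used throughout.
\begin{itemize}[leftmargin=*]
\item $M:=M_Z$ and $B:=\PP^{n-1}$. The form $\FS$ on $B$ is induced by $\ddb\log|z|^2$, and $\sigma$ is the associated probability measure. We write $\bar v:=\int_Bv\,d\sigma$.
\item $z=e^{t/2}\theta$ with $|\theta|=1$. We view $S^1$-invariant functions on $\C^n\setminus\{0\}$ as functions of $(t,\theta)\in\R\times B$. Thus $\partial_t=\frac12r\partial_r$, and Lebesgue measure $dV$ is a constant multiple of $e^{nt}dt\,d\sigma$.
\item $p(\theta):=\log|P(\theta)|^2$, with $P$ scaled so that $p\leq0$. Since $Z$ is smooth, $e^{-sp}\in L^1(\sigma)$ for $s<1$.
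\item $x_\pm:=\max\{\pm x,0\}$ for $x\in\R$.
\item $N$ is a sufficiently large integer. Constants $C$ may depend on $P$, but not on $N$ or on the potential at hand. Further dependence is shown by subscripts.
\end{itemize}

\section{Preliminaries}

\subsection{The manifolds $M_Z$}
Let $\overline M$ be obtained from $\PP^n\supset\C^n$ by the same two blow-ups as $M$, and let $H:=\overline M\setminus M$ be the hyperplane at infinity. For $k\geq1$, set
\begin{equation*}
\begin{split}
\psi_k&:=(n-1-d)\log|z|^2+\log\left(|P(z)|^2+|z|^{2d+2}\right)+k\log(1+|z|^2)\\
&\phantom{:}=nt+\log(1+e^{p-t})+k\log(1+e^t).
\end{split}
\end{equation*}
Since $p\leq0$, we have
\begin{equation}\label{trop}
0\leq\psi_k-nt-\max\{p-t,\,0,\,kt\}\leq(k+1)\log2.
\end{equation}

\begin{lemma}\label{reference}
The form $\omega_k:=\ddb\psi_k$ extends to a K\"ahler form on $\overline M$, and $dV_0:=e^{-\psi_1}dV$ extends to a smooth positive volume form on $\overline M$.
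\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the origin. In a chart $z=(s,sb)$ of the first blow-up, the ideal $(P)+\mathfrak m^{d+1}$ becomes $s^d\cdot(P(1,b),\,s)$. Hence $\overline M$ is the closure of the graph of the rational maps defined by $\mathfrak m$ and by $(P)+\mathfrak m^{d+1}$. It therefore embeds in a product of three projective spaces, and $\omega_k$ is the restriction of a positive combination of their Fubini-Study forms, because $n-1-d>0$.

In the same chart, $e^{-\psi_1}dV$ is a smooth positive volume form divided by $|P(1,b)|^2+|s|^2(1+|b|^2)^{d+1}$. This lifts to a smooth positive volume form on the second blow-up. Near $H$, the function $\psi_1-(n+1)\log|z|^2$ is smooth, which gives the same conclusion there.
\end{proof}

\begin{lemma}\label{distinct}
$M_Z$ and $M_{Z'}$ are biholomorphic if and only if $Z$ and $Z'$ are projectively equivalent.
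\end{lemma}

\begin{proof}
The set $\pi^{-1}(0)$ is the union of all compact connected analytic subsets of $M_Z$ of positive dimension. It has two irreducible components. One is a copy of $\PP^{n-1}$, and the other is a $\PP^1$-bundle over $Z$, so is not a projective space. They meet along $Z\subset\PP^{n-1}$. A biholomorphism $M_Z\to M_{Z'}$ therefore restricts to an automorphism of $\PP^{n-1}$ taking $Z$ to $Z'$. The converse is clear.
\end{proof}

\subsection{Moser-Trudinger inequalities}
For a bounded $\FS$-plurisubharmonic function $v$ on $B$, let $\MA(v)$ be the probability measure proportional to $(\FS+\ddb v)^{n-1}$. It does not charge $Z$. Let $\sE$ be the Monge-Amp\`ere energy, normalised by $\sE(a)=a$ for constants $a$, and set $\sJ(v):=\bar v-\sE(v)\geq0$. We recall from \cite{GZ} that $\sE$ is increasing and concave, that $\sup v\leq\bar v+C$, and that
\begin{equation}\label{concave}
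\sE(v')-\sE(v)\leq\int_B(v'-v)\MA(v).
\end{equation}

\begin{theorem}\label{MT}
The following hold for all bounded $\FS$-plurisubharmonic $v$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item \textnormal{(\cite[Theorem 1.1]{BB})} For each $\beta>0$, $\log\int_Be^{-\beta(v-\bar v)}d\sigma\leq C_\beta(1+\sJ(v))$.
\item \textnormal{(\cite{DT})} $\log\int_Be^{-n(v-\bar v)}d\sigma\leq n\sJ(v)+C$.
\item \textnormal{(\cite{Tia97,PSSW})} If $W_Z$ admits a K\"ahler-Einstein metric, then for some $\delta\in(0,1)$,
\[
\log\int_Be^{-(n+1-d)(v-\bar v)-(1-\frac1d)p}\,d\sigma\leq(n+1-d-\delta)\sJ(v)+C.
\]
\end{enumerate}
\end{theorem}

Part (iii) needs a word of explanation. The cited result says that on a Fano K\"ahler-Einstein manifold without non-trivial holomorphic vector fields, the Ding functional is bounded below by $\delta\sJ-C$. It extends to bounded potentials by monotone approximation, and it applies to $W_Z$ because $d\geq3$. We have $-K_{W_Z}=\mathcal O(n+1-d)$, and we apply the inequality to the pullback of $(n+1-d)v$ under $W_Z\to B$. This pullback preserves suprema and normalised energies. A smooth volume form on $W_Z$ pushes forward to a measure comparable to $e^{-(1-1/d)p}d\sigma$, and (iii) follows.

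\emph{From now on, we assume that $W_Z$ admits a K\"ahler-Einstein metric.} Interpolating between (ii) and (iii) gives the following.

\begin{lemma}[cf.~\cite{LS}]\label{interp}
For $0<a\leq1-\frac1d$ and $v$ as above,
\[
\log\int_Be^{-(n-ad)(v-\bar v)-ap}\,d\sigma\leq(n-ad-\delta a)\sJ(v)+C.
\]
\end{lemma}

\begin{proof}
Set $s:=\frac{ad}{d-1}\in[a,1]$, so that $n-ad=(1-s)n+s(n+1-d)$. The integrand is the product of the integrands in (ii) and (iii), raised to the powers $1-s$ and $s$ respectively. Now apply H\"older's inequality.
\end{proof}

\subsection{The weighted volume and its approximations}
For $x\geq-1$, set
\[
\ell(x):=n+x-d\,x_-.
\]
This function is concave, and $\ell\geq1$. The function
\[
\gamma\longmapsto\int_{-1}^\infty e^{-\gamma x}\ell(x)^{n-1}dx
\]
is strictly convex and proper on $(0,\infty)$. Up to a constant factor, it is the weighted volume functional of $M$ along the Euler field; cf.~\cite[Lemma 3.5]{CDb}. We define $c>0$ to be its critical point. Equivalently, $e^{-cx}\ell^{n-1}dx$ has barycentre $0$.

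On $I_N:=(-1,N+1)$, define
\[
w_N(x):=\left(1-\frac{x}{N+1}\right)^Ne^{-c_Nx},\qquad dm_N:=\frac{w_N\ell^{n-1}dx}{\int_{I_N}w_N\ell^{n-1}dx},
\]
where $c_N\in\R$ is the unique constant for which $m_N$ has barycentre $0$. Set
\[
h_N:=-(\log w_N)'=c_N+\frac{N}{N+1-x},\qquad a_N:=\int x_-\,dm_N.
\]

\begin{lemma}\label{weights}
We have $c_N\to c-1$, so that $w_N\to e^{-cx}$ locally smoothly. Moreover, there exists $\kappa\in(0,\frac12]$ such that for all large $N$:
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item $w_N\leq Ce^{-cx/2}$, $h_N\geq\frac c2$, and $h_N'\geq0$;
\item the density of $m_N$ is at least $\kappa$ on $(-1,1)$, and at least $C_k^{-1}$ on $(-1,k+1)$ once $N$ is large in terms of $k$;
\item $\frac\kappa2\leq a_N\leq1-\frac1d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma>0$. The weights $(1-\frac x{N+1})^Ne^{-(\gamma-1)x}$ converge to $e^{-\gamma x}$ and are bounded by $e^{x/(N+1)-\gamma x}$. The corresponding barycentres therefore converge. They are strictly decreasing in $\gamma$, so $c_N+1\to c$. Parts (i) and (ii) and the lower bound in (iii) follow.

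The upper bound in (iii) is Gr\"unbaum's argument. The density of $m_N$ is log-concave, hence so is $T(s):=m_N([s,\infty))$. By Jensen's inequality, $\log T(0)\geq\int\log T\,dm_N=-1$. Thus $a_N\leq1-T(0)\leq1-e^{-1}<\frac23\leq1-\frac1d$.
\end{proof}

\subsection{The compact approximations}
We realise the polynomial factor in $w_N$ by adding $N$ dimensions, as in the projective bundle constructions of \cite{AJL}. Give $\PP^{n+N}$ homogeneous coordinates $[z:\zeta]$ with $\zeta\in\C^{N+1}$. Blow up $\{z=0\}$, whose exceptional divisor is $B\times\PP^N$, and then blow up $Z\times\PP^N$. Call the result $Y_N$. The function
\[
\Psi:=(n-1-d)\log|z|^2+\log\left(|P(z)|^2|\zeta|^2+|z|^{2d+2}\right)+(N+1)\log(|z|^2+|\zeta|^2)
\]
is log-homogeneous of degree $n+N+1$. By the proof of Lemma \ref{reference}, it defines a smooth positively curved metric on $-K_{Y_N}$. In particular, $Y_N$ is Fano.

The group $K:=U(N+1)$ acts on $\zeta$, and its centre $T$ acts by rotating $z$. Automorphisms in the identity component of $\operatorname{Aut}(Y_N)$ descend to $\PP^{n+N}$, and they act trivially on $B$ because the projective automorphism group of $Z$ is finite. Hence the identity component of the centraliser of $T$ is $K^\C$. We will apply the following theorem to $Y_N$.

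\begin{theorem}[{\cite[Theorem 1.6]{HL}; see also \cite{CTZ,BWN}}]\label{compact}
Let $Y$ be a Fano manifold and $T\subset\operatorname{Aut}(Y)$ a circle. Suppose that the identity component of the centraliser of $T$ is $K^\C$, where $K$ is compact with centre $T$. Fix $\gamma\in\R$. For a smooth, positively curved, $K$-invariant metric $\Phi$ on $-K_Y$, let $x_\Phi$ be the canonically normalised Hamiltonian of $T$, and let $\nu_\Phi$ be the probability measure proportional to $e^{-\gamma x_\Phi}(\ddb\Phi)^{\dim Y}$. Let $\cE$ be a primitive of $\Phi\mapsto\nu_\Phi$, and set $\cD(\Phi):=-\cE(\Phi)-\log\int_Ye^{-\Phi}$. Suppose that for some $\varepsilon,A>0$ and all such $\Phi$,
\[
\cD(\Phi)\geq\varepsilon\inf_{\tau\in T^\C}J(\tau^*\Phi)-A,
\]
where $J$ is Aubin's functional. Then there is such a metric $\Phi$ for which $\nu_\Phi$ is proportional to $e^{-\Phi}$, and this metric minimises $\cD$.
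\end{theorem}

Let $\cH_N$ be the set of functions $\varphi(z):=\Phi(z,(1,0,\dots,0))$, where $\Phi$ is a metric on $-K_{Y_N}$ as in the theorem. The closure of this slice in $Y_N$ is $\overline M$, and $\Psi$ restricts to $\psi_{N+1}$. Each $\varphi\in\cH_N$ therefore has the following properties.
\begin{itemize}[leftmargin=*]
\item It is $S^1$-invariant, $\varphi-\psi_{N+1}\in C^\infty(\overline M)$, and $\omega_\varphi:=\ddb\varphi$ is K\"ahler on $\overline M$.
\item The Hamiltonian $x_\varphi:=\partial_t\varphi-n$ is smooth on $\overline M$ and equals $N+1$ precisely on $H$. For $\theta\notin Z$, it increases from $-1$ to $N+1$ as $t$ runs over $\R$.
\end{itemize}
In the chart $\zeta=(1,\eta)$, we have
\[
\Phi=\varphi\left(\frac{z}{\sqrt{1+|\eta|^2}}\right)+(n+N+1)\log(1+|\eta|^2).
\]
At $\eta=0$, the complex Hessian of $\Phi$ is thus the direct sum of $(\varphi_{i\bar j})$ and $(N+1-x_\varphi)\operatorname{Id}_N$. Take $\gamma=c_N$. When tested against $K$-invariant functions, $e^{-\Phi}$ becomes a fixed multiple of $e^{-\varphi}dV$, and $\nu_\Phi$ becomes the probability measure $\nu_\varphi$ proportional to $w_N(x_\varphi)\omega_\varphi^n$. The equation in Theorem \ref{compact} becomes
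\begin{equation}\label{approx}
w_N(x_\varphi)\det(\varphi_{i\bar j})=\lambda e^{-\varphi}\qquad\text{for a constant $\lambda>0$}.
\end{equation}

\subsection{The partial Legendre transform}
For $\varphi\in\cH_N$, $x\in I_N$, and $\theta\in B\setminus Z$, define
\[
\varphi_x(\theta):=\inf_{t\in\R}\bigl(\varphi(t,\theta)-(n+x)t\bigr)=:x_-\,p(\theta)+\ell(x)v_x(\theta).
\]
This is concave in $x$, and by Legendre duality,
\begin{equation}\label{legendre}
\varphi(t,\theta)-nt=\sup_{x\in I_N}\bigl(\varphi_x(\theta)+xt\bigr).
\end{equation}

\begin{lemma}\label{slices}
Each $v_x$ extends to a bounded $\FS$-plurisubharmonic function on $B$. Up to additive constants, the functionals of Theorem \ref{compact} for $Y_N$ and $\gamma=c_N$ are
\[
\cE_N(\varphi):=\int\ell(x)\sE(v_x)\,dm_N(x),\qquad\cD_N(\varphi):=-\cE_N(\varphi)-\log\int_{\C^n}e^{-\varphi}dV.
\]
\end{lemma}

\begin{proof}
The transform of $nt+\max\{p-t,0,(N+1)t\}$ is $x_-p$. By \eqref{trop}, $v_x$ is therefore bounded, uniformly in $x$.

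For $\theta\notin Z$, the infimum is attained at the unique point $t_x(\theta)$ where $x_\varphi=x$. The K\"ahler reduction of $\omega_\varphi$ at this level is the positive form
\[
(n+x)\FS+\ddb\varphi_x=\ell(x)(\FS+\ddb v_x)\qquad\text{on $B\setminus Z$}.
\]
Being bounded, $v_x$ extends across $Z$. The reduced form is the Schur complement of $\partial_t^2\varphi=\partial_tx_\varphi$ in the complex Hessian of $\varphi$. Hence the map $(x_\varphi,\theta)$ pushes $\omega_\varphi^n$ forward to a dimensional multiple of $\ell(x)^{n-1}\MA(v_x)\,dx$, and pushes $\nu_\varphi$ forward to $\MA(v_x)\,dm_N$.

Given another $\varphi'\in\cH_N$, we have $\varphi'_x(\theta)-\varphi_x(\theta)\leq(\varphi'-\varphi)(t_x(\theta),\theta)$. Combining this with \eqref{concave}, and then exchanging the roles of $\varphi$ and $\varphi'$, we find that
\[
\int(\varphi'-\varphi)\,d\nu_{\varphi'}\leq\cE_N(\varphi')-\cE_N(\varphi)\leq\int(\varphi'-\varphi)\,d\nu_\varphi.
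\]
It follows that $\cE_N$ is a primitive of $\varphi\mapsto\nu_\varphi$.
\end{proof}

Replacing $\varphi$ by $\varphi(t+s,\theta)-ns+s'$ adds $sx+s'$ to $\varphi_x$. This leaves $\cD_N$ unchanged, because $m_N$ has barycentre $0$. The function
\[
G(x):=\int_B\varphi_x\,d\sigma
\]
is concave, so we may choose $s$ and $s'$ in such a way that $G\leq G(0)=0$. We then call $\varphi$ \emph{normalised}, and we set
\[
\cG:=-\int G\,dm_N\geq0,\qquad\cJ:=\int\ell(x)\sJ(v_x)\,dm_N\geq0.
\]

For a probability measure $\mu$ on $I_N$, put $V_\mu:=\int\ell(x)v_x\,d\mu$ and $L_\mu:=\int\ell\,d\mu$. Then $V_\mu/L_\mu$ is $\FS$-plurisubharmonic. Since $\sJ$ is convex and $\bar p\leq0$,
\begin{equation}\label{average}
L_\mu\,\sJ(V_\mu/L_\mu)\leq\int\ell\,\sJ(v_x)\,d\mu,\qquad\overline{V_\mu}=\int G\,d\mu-\bar p\int x_-\,d\mu\geq\int G\,d\mu.
\end{equation}
In particular,
\begin{equation}\label{energy}
-\cE_N(\varphi)=\cJ-\overline{V_{m_N}}=\cJ+\cG+a_N\bar p.
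\end{equation}
If $\mu$ is concentrated on $(-1,k+1)$ and $\mu\leq\Lambda m_N$, then \eqref{average} and Theorem \ref{MT}(i) give
\begin{equation}\label{skoda}
\log\int_Be^{-\beta V_\mu}d\sigma\leq-\beta\int G\,d\mu+C_{\beta,k,\Lambda}(1+\cJ)\qquad\text{for all $\beta>0$}.
\end{equation}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

\subsection{Uniform coercivity}
The point of the next proposition is that its constants do not depend on $N$.

\begin{prop}\label{coercive}
Every normalised $\varphi\in\cH_N$ satisfies
\begin{equation}\label{coer}
\cJ+\cG\leq C\bigl(\cD_N(\varphi)+C\bigr).
\end{equation}
Moreover, there is a constant $C_*>0$, independent of $N$ and $\varphi$, such that
\begin{equation}\label{upper}
\varphi-nt\leq\max\{p-t,\,0,\,(N+1)(t+C_*)\}+2C_*.
\end{equation}
\end{prop}

\begin{proof}
We first integrate out the variable $t$.

\begin{claim}\label{oned}
Let $\mu$ be an absolutely continuous probability measure on $I_N$ with barycentre $0$ and median $x_0$. Set $b:=\int|x-x_0|\,d\mu$ and $a:=\int x_-\,d\mu$. Then
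\[
\int_{\C^n}e^{-\varphi}dV\leq\frac Cb\int_Be^{-V_\mu-ap}\,d\sigma.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{oned}]
Let $\mu_\pm$ be twice the restriction of $\mu$ to $\{\pm(x-x_0)>0\}$. These are probability measures with barycentres $\pm b$. Set $U_\pm:=\int\varphi_x\,d\mu_\pm$, so that $\frac12(U_++U_-)=V_\mu+ap$. By \eqref{legendre}, we have $\varphi-nt\geq U_\pm\pm bt$. Hence
\[
\varphi-nt\geq V_\mu+ap+\left|bt+\tfrac12(U_+-U_-)\right|.
\]
The claim follows by integrating $e^{-(\varphi-nt)}$, first in $t$ and then in $\theta$.
\end{proof}

Take $\mu=m_N$. Then $b\geq\kappa$ by Lemma \ref{weights}(ii), and $L_\mu=n-a_Nd$. Lemma \ref{weights}(iii) allows us to apply Lemma \ref{interp} to $V_\mu/L_\mu$. Together with \eqref{average}, this yields
\[
\log\int e^{-\varphi}dV\leq-\overline{V_{m_N}}+\left(1-\frac{\delta a_N}{n}\right)\cJ+C.
\]
In view of \eqref{energy}, we deduce that
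\begin{equation}\label{first}
\cD_N(\varphi)\geq\frac{\delta\kappa}{2n}\,\cJ-C.
\end{equation}

Next, let $\mu$ be the uniform probability measure on $(-\kappa,\kappa)$. Concavity and $G(0)=0$ give $G(\kappa x)\geq\kappa G(x)$. Since $G\leq0$ and the density of $m_N$ is at least $\kappa$ on $(-1,1)$,
\[
-\int G\,d\mu\leq-\frac\kappa2\int_{-1}^1G\,dx\leq\frac12\cG.
\]
Claim \ref{oned}, the Cauchy-Schwarz inequality, and \eqref{skoda} with $\beta=2$ now give
\[
\log\int e^{-\varphi}dV\leq\frac12\cG+C(1+\cJ).
\]
By \eqref{energy}, $\cD_N(\varphi)\geq\frac12\cG-C(1+\cJ)$. This and \eqref{first} prove \eqref{coer}.

Finally, since $G\leq0$,
\[
\ell(x)v_x\leq\ell(x)(\bar v_x+C)=G(x)-x_-\bar p+C\ell(x)\leq C_*(x+2).
\]
Substitute this into \eqref{legendre}. The resulting function of $x$ is piecewise linear, so its supremum is one of its values at $-1$, $0$, and $N+1$. This gives \eqref{upper}.
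\end{proof}

\begin{corollary}\label{solutions}
For all large $N$, equation \eqref{approx} has a normalised solution $\varphi_N\in\cH_N$ with $\cJ+\cG\leq C$ and $C^{-1}\leq\lambda\leq C$.
\end{corollary}

\begin{proof}
Let $\varphi\in\cH_N$ be normalised, and let $\Phi$ be the corresponding metric on $-K_{Y_N}$. By \eqref{upper} and \eqref{trop}, $S:=\sup(\Phi-\Psi)\leq C_N$. Aubin's functional, taken relative to $\Psi$, is at most minus the unweighted energy of $\Phi-S$. Along the segment from $\Psi$ to $\Phi-S$, the velocity is non-positive and the weight $e^{-c_Nx}$ lies between two positive constants depending on $N$. Using \eqref{energy} and \eqref{coer}, we obtain
\[
J(\Phi)\leq C_N\bigl(S-\cE_N(\varphi)+\cE_N(\psi_{N+1})\bigr)\leq C_N\bigl(\cD_N(\varphi)+C_N\bigr).
\]
Every metric can be normalised by an element of $T^\C$ and a constant, so Theorem \ref{compact} applies. It yields a solution $\varphi_N$ of \eqref{approx} that minimises $\cD_N$, and we normalise this solution.

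To bound the minimum, consider
\[
\chi:=nt+\log(1+e^{p-t})+(N+1)\log\left(1+\frac{e^t}{N+1}\right)\in\cH_N.
\]
The last term is at most $e^t$, so $\int e^{-\chi}dV\geq C^{-1}$. For $0<x<N+1$, the last term is at least $x\log(1+e^t/x)\geq xt-x\log x$, so $\chi_x\geq-x\log x$. For $-1<x\leq0$, the middle term is at least $x_-(p-t)$, so $\chi_x\geq x_-p$. By Lemma \ref{weights}(i) and the monotonicity of $\sE$,
\[
\cE_N(\chi)\geq-\int_{\{x>0\}}x\log x\,dm_N\geq-C.
\]
Hence $\cD_N(\varphi_N)\leq\cD_N(\chi)\leq C$, and \eqref{coer} gives $\cJ+\cG\leq C$.

Both $\cD_N(\varphi_N)$ and $\cE_N(\varphi_N)$ are now bounded, and therefore so is $\log\int e^{-\varphi_N}dV$. The integral of the left-hand side of \eqref{approx} is a dimensional multiple of $\int w_N\ell^{n-1}dx$, which has a positive limit. This bounds $\lambda$ from both sides.
\end{proof}

\subsection{A lower bound on the potentials}
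In this subsection and the next two, we write $\varphi$, $\omega$, and $x$ for $\varphi_N$, $\omega_{\varphi_N}$, and $x_{\varphi_N}$. We also write $h:=h_N(x)$ and $h':=h_N'(x)$.

\begin{prop}\label{lower}
For each $k\geq1$, we have $\varphi\geq\psi_k-C_k$ once $N$ is large in terms of $k$.
\end{prop}

\begin{proof}
Set $u:=\varphi-\psi_k$. For $N\geq k$, this function is smooth on $M$ and tends to $+\infty$ along $H$.

\begin{claim}\label{integrable}
$\int_Me^{-3u}dV_0\leq C_k$.
\end{claim}

\begin{proof}[Proof of Claim \ref{integrable}]
For $j\in\{-1,0,k\}$, let $\mu_j$ be the uniform probability measure on $(j,j+\frac1{12})$, and set $V_j:=V_{\mu_j}$. By \eqref{legendre} and $p\leq0$,
\[
\varphi-nt\geq V_j+j_-p+jt+\frac t{24}.
\]
By \eqref{trop}, $\psi_k-nt\leq\max_j(j_-p+jt)+C_k$. Hence
\[
u\geq\min_jV_j-\frac{|t|}{24}-C_k.
\]
Moreover, \eqref{trop} gives $\psi_1-nt\geq\frac14(|t|+p)$. It follows that
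\[
\int_Me^{-3u}dV_0\leq C_k\int_\R e^{-|t|/8}dt\,\sum_j\int_Be^{-3V_j-p/4}\,d\sigma.
\]
By Lemma \ref{weights}(ii), $\mu_j\leq C_km_N$, so $-\int G\,d\mu_j\leq C_k\cG$. The Cauchy-Schwarz inequality, \eqref{skoda} with $\beta=6$, and Corollary \ref{solutions} bound the right-hand side.
\end{proof}

We conclude using B{\l}ocki's form of the Alexandrov-Bakelman-Pucci argument \cite{Blo}. Since $\overline M$ is compact, every point is the centre of a holomorphic coordinate ball $\{|y|\leq1\}$ in which, with uniform constants, $\omega_k\geq\varepsilon\,\ddb|y|^2$, the vector field $\partial_t$ is bounded, and $dV_0$ is comparable to Lebesgue measure. Here $\varepsilon=\varepsilon(k)\in(0,1)$.

Take such a ball centred at a minimum point of $u$, and set $\tilde u:=u+\varepsilon|y|^2$. Let $\Gamma$ be the set of points of the open ball, off $H$, at which
\[
D^2\tilde u\geq0,\qquad|D\tilde u|<\frac\varepsilon2,\qquad\tilde u\leq\min u+\varepsilon.
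\]
For $|b|<\frac\varepsilon2$, the function $\tilde u-\langle b,y\rangle$ attains its minimum at a point of $\Gamma$. Thus $D\tilde u(\Gamma)$ contains the ball of radius $\frac\varepsilon2$.

On $\Gamma$, we have $x=x_{\psi_k}+\partial_tu\leq C_k$, so that $w_N(x)\geq C_k^{-1}$ for large $N$. Since $e^{-\psi_k}dV\leq dV_0$, equation \eqref{approx} gives $\omega^n\leq C_ke^{-u}dV_0$ on $\Gamma$. We also have $0\leq\ddb\tilde u\leq\omega$ there, and $\det D^2\tilde u\leq C\det(\tilde u_{i\bar j})^2$ because $D^2\tilde u\geq0$. By the area formula,
\[
C_k^{-1}\leq\int_\Gamma\det D^2\tilde u\leq C_k\int_\Gamma e^{-2u}dV_0\leq C_ke^{\min u}\int_Me^{-3u}dV_0.
\]
Claim \ref{integrable} now gives $\min u\geq-C_k$.
\end{proof}

\subsection{Growth along the flow}
So far, $\varphi$ is bounded from above uniformly in $N$ only on $\{t\leq-C_*\}$. We now transport this bound along the flow of $\partial_t$.

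Let $\xi:=\sum_iz_i\partial_{z_i}$, which acts on $S^1$-invariant functions as $\partial_t$. Since $x=\xi\varphi-n$, we have $\nabla^{1,0}x=\xi$. Set
\[
q:=|\xi|_\omega^2=\partial_tx,\qquad\cL:=\Delta_\omega-h\,\partial_t,
\]
where $\Delta_\omega:=\tr_\omega\ddb$. Applying $\ddb$ and $\xi$ to the logarithm of \eqref{approx}, we obtain on $M$
\begin{equation}\label{identities}
\rho_\omega=\omega-h\,\ddb x-h'\,i\partial x\wedge\bar\partial x,\qquad\Delta_\omega x=hq-x.
\end{equation}
For the second identity, we have used $\Delta_\omega x=\operatorname{div}\xi=n+\xi\log\det(\varphi_{i\bar j})$. It says that $\cL x=-x$.

\begin{prop}[{cf.~\cite[proof of Proposition 2.4]{CDb}}]\label{flow}
On $M$, we have
\begin{equation}\label{gradient}
q\leq C(x+2)
\end{equation}
and
\begin{equation}\label{growth}
x+|\varphi-\psi_1|\leq C(1+|z|)^{C}.
\end{equation}
\end{prop}

\begin{proof}
On a shrinker, \eqref{gradient} follows from the non-negativity of the scalar curvature. Here we prove it directly. The Bochner formula for the holomorphic vector field $\xi$, together with \eqref{identities}, gives
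\[
\Delta_\omega q=|\nabla\xi|^2-\operatorname{Ric}(\xi,\bar\xi)=|\nabla\xi|^2-q+h\,\partial_tq+h'q^2.
\]
Since $h'\geq0$ and $|\nabla\xi|^2\geq\frac1n(\Delta_\omega x)^2$, the function $Q:=\frac c2q-x$ satisfies
\[
\cL Q\geq\frac c{2n}(hq-x)^2-Q.
\]
Now $Q$ is smooth on $\overline M$ and equals $-(N+1)$ on $H$. If its maximum is positive, then it is attained in $M$. At that point, $\cL Q\leq0$, and $hq-x\geq Q>0$ because $h\geq\frac c2$. Hence $Q\leq\frac{2n}c$ everywhere, which proves \eqref{gradient}.

By \eqref{upper}, \eqref{trop}, and Proposition \ref{lower}, we have $|\varphi-\psi_1|\leq C$ on $\{t\leq-C_*\}$. Set $t_0:=-C_*-1$. Since $\varphi$ is convex in $t$ and $\partial_t\psi_1\leq n+1$, for $t\leq t_0$ we have
\[
x(t,\theta)+n\leq\varphi(t_0+1,\theta)-\varphi(t_0,\theta)\leq C.
\]
Along a flow line of $\partial_t$, inequality \eqref{gradient} reads $\partial_t(x+2)\leq C(x+2)$. Therefore $x+2\leq Ce^{C(t-t_0)}$ for $t\geq t_0$. The potential is the integral of its Hamiltonian along the flow:
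\[
(\varphi-\psi_1)(t,\theta)=(\varphi-\psi_1)(t_0,\theta)+\int_{t_0}^t(x-x_{\psi_1})(s,\theta)\,ds.
\]
As $|x_{\psi_1}|\leq1$, this gives \eqref{growth}.
\end{proof}

\subsection{Higher order estimates}

\begin{prop}\label{higher}
On every compact subset of $M$, the functions $u:=\varphi_N-\psi_1$ are bounded in $C^j$ for every $j$, and the forms $\omega_{\varphi_N}$ are uniformly equivalent to $\omega_1$, independently of large $N$.
\end{prop}

\begin{proof}
Set $\tau:=\tr_{\omega_1}\omega$. The Aubin-Yau inequality \cite[Lemma 3.7]{Sze} states that
\[
\Delta_\omega\log\tau\geq-\frac{\tr_{\omega_1}\rho_\omega}{\tau}-A_0\tr_\omega\omega_1,
\]
where $A_0\geq0$ depends only on $(\overline M,\omega_1)$. The form $\ddb x$ is the Lie derivative of $\omega$ along $\partial_t$, and the Lie derivative of $\omega_1$ is bounded on $\overline M$. Hence $\tr_{\omega_1}\ddb x\geq\partial_t\tau-C\tau$. Using \eqref{identities} and $h,h'\geq0$, we find that
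\[
\cL\log\tau\geq-1-Ch-A_0\tr_\omega\omega_1.
\]
On the other hand, $\cL u=n-\tr_\omega\omega_1-h(x-x_{\psi_1})$. With $A:=A_0+1$, it follows that
\[
\cL(\log\tau-Au)\geq\tr_\omega\omega_1+h\bigl(A(x-1)-C\bigr)-1-An.
\]

For fixed $N$, the function $\tau$ is bounded on $\overline M$, whereas $u\to+\infty$ along $H$. So $\log\tau-Au$ attains its maximum in $M$. At that point, the last inequality and $h\geq\frac c2$ force $x\leq C$. For large $N$, this gives $h\leq C$ and $w_N(x)\geq C^{-1}$, and then $\tr_\omega\omega_1\leq C$. By \eqref{approx} and Proposition \ref{lower}, we also have $\omega^n\leq C\omega_1^n$ there. Thus $\tau\leq(\omega^n/\omega_1^n)(\tr_\omega\omega_1)^{n-1}\leq C$ at the maximum point. Since $u\geq-C$, we conclude that
\[
\tau\leq Ce^{Au}\qquad\text{on $M$}.
\]

By \eqref{growth}, the functions $u$, $x$, and $\tau$ are locally uniformly bounded. Equation \eqref{approx} takes the form
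\[
(\omega_1+\ddb u)^n=\frac{\lambda'e^{-u}}{w_N(x_{\psi_1}+\partial_tu)}\,dV_0,\qquad C^{-1}\leq\lambda'\leq C,
\]
so $\omega$ is locally uniformly equivalent to $\omega_1$. The bound on $\Delta_{\omega_1}u$ gives local $C^{1,\alpha}$-bounds on $u$, and so the right-hand side is locally bounded in $C^\alpha$. A solution of the complex Monge-Amp\`ere equation with bounded Laplacian and positive H\"older density satisfies an interior $C^{2,\alpha'}$-estimate for some $\alpha'>0$ \cite{Wan}. The Schauder estimates then bound all higher derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
By Proposition \ref{higher}, a subsequence of $\varphi_N-\psi_1$ converges locally smoothly on $M$. Write the limit as $\varphi-\psi_1$, and set $\omega:=\ddb\varphi$ and $x:=\partial_t\varphi-n$. Then $\omega$ is a K\"ahler form on $M$. Let $g$ be the associated metric. Since $h_N\to c$ and $h_N'\to0$ locally uniformly, \eqref{identities} becomes
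\[
\rho_\omega+c\,\ddb x=\omega.
\]
This is \eqref{soliton} with $f:=cx$. The vector field $X=\nabla^gf=c(\xi+\bar\xi)=c\,r\partial_r$ is real holomorphic.

We next show that $g$ is complete. Proposition \ref{lower} gives $\varphi\geq\psi_k-C_k\geq(n+k)t-C_k$ for every $k$, and $\varphi\leq C$ on $\{t=0\}$. By convexity, for $t>0$,
\[
x(t,\theta)\geq\frac{\varphi(t,\theta)-\varphi(0,\theta)}{t}-n\geq k-\frac{C_k}t.
\]
As $k$ is arbitrary and $\pi$ is proper, $x$ is a proper function on $M$. Estimate \eqref{gradient} passes to the limit and shows that $\sqrt{x+2}$ is Lipschitz with respect to $g$. A Riemannian manifold carrying a proper Lipschitz function is complete.

Finally, $\pi:M\to\C^n$ is a resolution of the flat K\"ahler cone. By \cite[Theorem A]{CDa}, every complete shrinking gradient K\"ahler-Ricci soliton on a resolution of a K\"ahler cone has quadratic curvature decay. By \cite[Theorem A]{CDS}, $M$ is then a resolution of the tangent cone $C_0$ of $g$, with $X$ mapping to the radial vector field. Both $C_0$ and $\C^n$ are the Remmert reduction of $M$, so they are biholomorphic. The regular functions on $C_0$ are spanned by the holomorphic eigenfunctions of $X=c\,r\partial_r$, which are the homogeneous polynomials. Hence $C_0=\C^n$ as an affine variety.\qed

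\subsection{Proof of Theorem \ref{thmA}}
Fix $n\geq5$ and $3\leq d\leq n-2$. If $P=z_1^d+\dots+z_n^d$, then $W_Z$ is a Fano Fermat hypersurface, which admits a K\"ahler-Einstein metric \cite{Tia00,AGP}. It has no non-trivial holomorphic vector fields, so by the implicit function theorem, $W_Z$ admits such a metric for all $P$ in a neighbourhood $\mathcal U$ of the Fermat polynomial.

The dimension of $\mathcal U$ is $\binom{n+d-1}{d}\geq\binom{n+2}{3}>n^2$. Each $\operatorname{GL}(n,\C)$-orbit therefore has measure zero, and $\mathcal U$ meets uncountably many orbits. By Theorem \ref{thmB} and Lemma \ref{distinct}, these orbits give pairwise non-biholomorphic shrinkers with the stated properties.

If $n=5$ and $d=3$, then $W_Z$ is a smooth cubic fourfold. Every smooth cubic fourfold admits a K\"ahler-Einstein metric \cite{Liu}, so Theorem \ref{thmB} applies to every smooth cubic threefold $Z$.\qed

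\end{document}
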